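\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bC{\mathbb C}
\newcommand\bQ{\mathbb Q}
\newcommand\bZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cX{\mathcal X}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\title{\bf Linearity, property (T) and Connes embeddability for\\ discrete quantum groups}
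\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Malcev's theorem a finitely generated linear group is residually finite, so it has the factorization property and is hyperlinear. We show that none of these conclusions holds for unimodular discrete quantum groups: there is a finitely generated linear one whose von Neumann algebra is not Connes embeddable. It is a $2$-cocycle twist of a residually finite quantum group, so Connes embeddability is not determined by the representation category. The proof rests on a Kesten-type inequality for property (T) quantum groups inside matrix ultraproducts. This inequality is vacuous for ordinary groups.
\end{abstract}

\tableofcontents

\section*{Introduction}

Finite-dimensional approximation of a finitely generated group is organized around the implications
\begin{equation}\label{eq:chain}
 \text{linear}\ \Longrightarrow\ \text{residually finite}\ \Longrightarrow\ \text{property (F)}\ \Longrightarrow\ \text{hyperlinear}.
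\end{equation}
The first is Malcev's theorem \cite{mal}. Property (F) is Kirchberg's factorization property, and the second arrow can be reversed in the presence of property (T) \cite{kirch}. Bhattacharya, Brannan, Chirvasitu and Wang \cite{bbcw} established the last two implications, and Kirchberg's converse, for discrete quantum groups of Kac type. They modeled their definition of residual finiteness on Malcev's theorem. We show that the remaining implication fails, and that linearity does not even imply the last term of \eqref{eq:chain} (see Theorem~\ref{th.example}).

\begin{mainthm}\label{th.1}
There is a finitely generated discrete quantum group of Kac type which is linear but not hyperlinear. Moreover, its compact dual is monoidally equivalent to the dual of a residually finite discrete quantum group.
\end{mainthm}

In particular, neither Connes embeddability nor property (F) is invariant under monoidal equivalence of Kac type quantum groups. The example is a double crossed product of two residually finite quantum groups, so that operation does not preserve these properties either.

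The obstruction comes from the following rigidity statement (Theorem~\ref{th.kesten}). Here $r(\sigma)\le\dim\sigma$ is the norm of the fusion graph of $\sigma$.

\begin{mainthm}\label{th.2}
Let $\Gamma$ be a discrete quantum group with property (T), let $\sigma$ be a real unitary representation of $\Gamma$ on $\bC^M$, and let $\pi$ be a unitary representation of $\Gamma$ in a tracial matrix ultraproduct $(\cM,\tau)$. If the columns of an $M\times k$ matrix $\xi$ over $\cM$ intertwine $\pi$ with $\sigma\otimes\pi$, then
\[
 \sum_{i,j}\tau(\xi_{ij}^*\xi_{ij})\le r(\sigma)\,\|(\xi_{ij})\|\,\|(\xi_{ij}^*)\|.
\]
\end{mainthm}

With $M$ in place of $r(\sigma)$ the inequality holds in every tracial von Neumann algebra. For an ordinary group $r(\sigma)=M$ always, because $\sigma$ factors through a compact group. A discrete quantum group, on the other hand, can be dense in a compact quantum group that is not coamenable, and then the inequality has content.

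To use it we attach to $\sigma$ a twisted product $\Gamma_\sigma$ of $\Gamma$ with the dual of a free orthogonal quantum group. For this family the obstruction is the only one (Theorem~\ref{th.twist}).

\begin{mainthm}\label{th.3}
Let $\Gamma$ be a hyperlinear discrete quantum group with property (T). All the twisted products $\Gamma_\sigma$ are hyperlinear if and only if the quantum Bohr compactification of $\Gamma$ is coamenable.
\end{mainthm}

Some words on the terms in Theorem~\ref{th.1} and on earlier work are in order. \emph{Linearity} is the inner linearity of Banica and Bichon \cite{bb}: the group algebra has a finite-dimensional module, not necessarily unitary, whose tensor powers are jointly faithful. \emph{Residual finiteness} asks for a separating family of finite-dimensional $*$-representations. The $q$-deformations of compact simple Lie groups are linear \cite{ab} and are not residually finite. That failure is forced by their not being of Kac type, and their duals are amenable. In the Kac case we know of no earlier linear example without property (F).

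\emph{Hyperlinearity} means that the von Neumann algebra of the quantum group embeds in a tracial matrix ultraproduct. It holds for the free orthogonal and unitary quantum groups \cite{bcv,bw,chi15,chi20}. In \cite{behy} it was transported along the monoidal equivalences between quantum automorphism groups; Theorem~\ref{th.1} shows that there is no general principle of this kind. Non-hyperlinear groups were recently found by Alekseev, Liu and Thom \cite{alt,thom}. By \eqref{eq:chain} they cannot be linear. We use their theorem that commutants with spectral gap are internal. Their obstruction, a Kazhdan subgroup conjugated properly into itself, also obstructs linearity, and so we need a different one.

The idea behind Theorem~\ref{th.2} is that property (T) gives the irreducible pieces of an \emph{approximate} representation well-defined fusion multiplicities with every \emph{exact} finite-dimensional representation, however large. This is in the spirit of the self-improvement of almost automorphisms in \cite{kun,kt}. The final estimate by a graph norm recalls Popa's restrictions on the Jones index \cite{popa}.

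Section~\ref{se.prel} fixes notation and states the results we quote. Section~\ref{se.kesten} proves Theorem~\ref{th.2}. Section~\ref{se.twist} constructs $\Gamma_\sigma$, gives a criterion for its linearity, and proves Theorem~\ref{th.3}. In Section~\ref{se.bicr} we apply all this to a bicrossed product coming from a lattice in $PGL_3(\bQ_2)$.

\section{Preliminaries}\label{se.prel}

Throughout, $\Gamma$ is a discrete quantum group of Kac type whose group algebra $\cA$ has countable dimension. Thus $\cA$ is a CQG algebra with coproduct $\Delta(a)=\sum a_{(1)}\otimes a_{(2)}$, counit $\varepsilon$, an involutive $*$-preserving antipode $S$, and a faithful Haar trace $h$. A \emph{representation} of $\Gamma$ is a unital $*$-representation of $\cA$. A \emph{module} is a module over the algebra $\cA$, with no condition on the involution. Tensor products of either are formed with $\Delta$. A matrix is \emph{orthogonal} if it is unitary and its entries are self-adjoint. We write $\Tr$ and $\tr$ for the unnormalized and normalized matrix traces, and $\|T\|_2=\Tr(T^*T)^{1/2}$.

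\subsection{Finite-dimensional representations}

The dual of a representation $\rho$ on $\bC^M$ is $\rho^*(a)=\rho(Sa)^t$. We call $\rho$ \emph{real} if $\rho^*=\rho$. In that case the vector $\sum_i e_i\otimes e_i$ is invariant under $\rho\otimes\rho$. For any $\rho$, the sum $\rho\oplus\rho^*$ is real in a suitable orthonormal basis.

\begin{definition}
For a real finite-dimensional representation $\sigma$ put
\[
 r(\sigma)=\lim_{\ell\to\infty}\big(\dim\End(\sigma^{\otimes\ell})\big)^{1/2\ell}\le\dim\sigma .
\]
We call $\sigma$ \emph{amenable} if $r(\sigma)=\dim\sigma$.
\end{definition}

The dimensions are supermultiplicative, so the limit is a supremum. Hence every irreducible representation occurs in $\sigma^{\otimes\ell}$ at most $r(\sigma)^\ell$ times.

The matrix coefficients of the tensor powers of $\sigma$ span a Kac type CQG algebra $\cH_\sigma\subset\cA^*$ under convolution. It is generated by the orthogonal corepresentation $w$ given by $w_{ij}(a)=\sigma(a)_{ij}$, and its irreducible corepresentations are the irreducible constituents of the $\sigma^{\otimes\ell}$. The union of the $\cH_\sigma$ is the CQG algebra of the quantum Bohr compactification of $\Gamma$ \cite{sol}. We use the Kesten and F{\o}lner criteria in the following form.

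\begin{proposition}[\cite{ban99,hi,kyed}]\label{pr.folner}
The representation $\sigma$ is amenable if and only if $\cH_\sigma$ is coamenable. In that case, for every $\epsilon>0$ there is a finite set $\Phi$ of irreducible corepresentations of $\cH_\sigma$ with
\[
 \sum_{x\in\partial\Phi}(\dim x)^2<\epsilon\sum_{x\in\Phi}(\dim x)^2 ,
\]
where $\partial\Phi$ consists of those $x\in\Phi$ for which $x\otimes\sigma$ has a constituent outside $\Phi$.
\end{proposition}

So the quantum Bohr compactification is coamenable exactly when every real $\sigma$ is amenable.

\subsection{Linearity and hyperlinearity}

A \emph{matrix ultraproduct} is a tracial ultraproduct $(\cM,\tau)=\prod_\omega(B(H_n),\tr)$ with all $H_n$ finite-dimensional.

\begin{definition}
Suppose that $\cA$ is finitely generated. Then $\Gamma$ is
\begin{itemize}
\item \emph{linear} if there is a finite-dimensional module whose tensor powers are jointly faithful on $\cA$;
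\item \emph{residually finite} if the finite-dimensional representations are jointly faithful on $\cA$;
\item \emph{hyperlinear} if there is a $*$-homomorphism $\pi$ from $\cA$ to a matrix ultraproduct with $\tau\circ\pi=h$.
\end{itemize}
\end{definition}

For groups these are the usual notions, with linearity taken over $\bC$. Property (F) means that $h$ is an amenable trace. It follows from residual finiteness and implies hyperlinearity \cite[Section 2]{bbcw}.

\subsection{Property (T)}

Recall that $\Gamma$ has property (T) if every representation with almost invariant vectors has a non-zero invariant vector \cite{fim}. We need a version for Hilbert bimodules, that is, Hilbert spaces with commuting $*$-representations of $\cA$ and $\cA^{op}$.

\begin{lemma}\label{le.T}
If $\Gamma$ has property (T), there are $\kappa>0$ and an orthogonal corepresentation $u\in M_N(\cA)$, whose entries generate $\cA$, such that
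\begin{equation}\label{eq:T}
 \sum_{a,b}\|u_{ab}\zeta-\zeta u_{ab}\|^2\ge\kappa\|\zeta\|^2
\end{equation}
whenever $\zeta$ is a vector in a Hilbert bimodule that is orthogonal to the central vectors.
\end{lemma}

\begin{proof}
By \cite[Propositions 3.3 and 3.4]{fim} there is a finite generating Kazhdan set of corepresentations. Let $u$ be the direct sum of its members and their conjugates, written in a basis in which it is orthogonal. On a bimodule, $\theta(a)\zeta=\sum a_{(1)}\zeta S(a_{(2)})$ is a representation. The left side of \eqref{eq:T} and $\sum\|\theta(u_{ab})\zeta-\delta_{ab}\zeta\|^2$ both equal $2N\|\zeta\|^2-2\sum\langle u_{ab}\zeta u_{ab},\zeta\rangle$. So the central vectors are the $\theta$-invariant ones, and \eqref{eq:T} is the Kazhdan inequality for $\theta$.
\end{proof}

\begin{theorem}[Alekseev--Liu--Thom \cite{alt}]\label{th.alt}
Let $z_1,\dots,z_m$ be unitaries in $\cM=\prod_\omega B(H_n)$ with relative commutant $C$. Suppose that for some $\kappa'>0$ and all $x\in\cM$,
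\[
 \sum_j\|[z_j,x]\|_{L^2(\tau)}^2\ge\kappa'\|x-E_C(x)\|_{L^2(\tau)}^2 .
\]
Then $C=\prod_\omega A_n$ for some unital $*$-subalgebras $A_n\subset B(H_n)$.
\end{theorem}

If $\Gamma$ has property (T), this applies to $C=\pi(\cA)'\cap\cM$ for every unital $*$-homomorphism $\pi:\cA\to\cM$. Indeed, take the unitaries $e^{\mathrm ix}$ with $x=\pi(u_{ab})$, and use \eqref{eq:T} together with $|s-t|\le2|e^{\mathrm is}-e^{\mathrm it}|$ on $[-1,1]$.

\section{Property (T) bounds intertwiners in matrix ultraproducts}\label{se.kesten}

For a matrix $\xi=(\xi_{ij})$ of operators write $\bar\xi=(\xi_{ij}^*)$. The goal of this section is the following inequality.

\begin{theorem}\label{th.kesten}
Let $\Gamma$ have property (T), let $\sigma$ be a real representation on $\bC^M$, and let $\pi:\cA\to\cM$ be a unital $*$-homomorphism into a matrix ultraproduct. If $\xi\in M_{M\times k}(\cM)$ satisfies
\[
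 (\sigma\otimes\pi)(a)\,\xi=\xi\,(1_k\otimes\pi(a))\qquad(a\in\cA),
\]
then $\sum_{i,j}\tau(\xi_{ij}^*\xi_{ij})\le r(\sigma)\|\xi\|\|\bar\xi\|$.
\end{theorem}

The proof takes four lemmas. Fix $u$, $N$ and $\kappa$ as in Lemma~\ref{le.T}. Limits in $n$ are taken along $\omega$, and ``for large $n$'' means for all $n$ in some set belonging to $\omega$.

\subsection{Approximate representations}

A \emph{model} is an $N\times N$ matrix $X=(X_{ab})$ of self-adjoint operators on a Hilbert space $H_X$ of finite dimension $d_X\ge1$, with $\|X\|\le N$. If $\rho$ is a finite-dimensional representation, then
\[
 (\rho\otimes X)_{ab}=\sum_c\rho(u_{ac})\otimes X_{cb}
\]
is again a model, since $\rho(u)$ is orthogonal. Write $B(X,Y)$ for the space of all linear maps $H_X\to H_Y$ with the Hilbert--Schmidt norm. For $T\in B(X,Y)$ put
\[
 (\partial T)_{ab}=Y_{ab}T-TX_{ab},\qquad\|\partial T\|_2^2=\sum_{a,b}\|(\partial T)_{ab}\|_2^2 .
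\]
The map $\partial$ obeys the Leibniz rule, and $\|\partial(T^*)\|_2=\|\partial T\|_2\le2N^2\|T\|_2$. We also have
\begin{equation}\label{eq:abs}
 \|\partial|T|\|_2\le\sqrt2\,\|\partial T\|_2 .
\end{equation}
To see this, let $\tilde T=\left(\begin{smallmatrix}0&T^*\\T&0\end{smallmatrix}\right)$. Expansion in an eigenbasis of $\tilde T$ gives $\|[x,|\tilde T|]\|_2\le\|[x,\tilde T]\|_2$ for every $x$; take $x=X_{ab}\oplus Y_{ab}$. The norm bound on the models plays no role here.

We need a form of Frobenius reciprocity. An element $T\in B(X,\rho\otimes Y)$ is a column $(T_i)$ of maps $H_X\to H_Y$. So $T\mapsto\bar T=(T_i^*)$ is an antiunitary map onto $B(Y,\rho^*\otimes X)$, and
\begin{equation}\label{eq:frob}
 \|\partial\bar T\|_2=\|\partial T\|_2 .
\end{equation}
Indeed, the components of $\partial T$ are $\sum_{c,j}\rho(u_{ac})_{ij}Y_{cb}T_j-T_iX_{ab}$. Apply the scalar unitary $\rho(u)^*$ in the indices $(a,i)$ and take adjoints. The result is $T_j^*Y_{cb}-\sum_{a,i}\rho^*(u_{ca})_{ji}X_{ab}T_i^*$, and these are the components of $-\partial\bar T$.

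Call $X$ a \emph{$c$-expander} if $\|\partial T\|_2\ge c\|T-\tr(T)\|_2$ for all $T\in B(X,X)$. In that case, for any model $Y$ and any unit vector $T\in B(X,Y)$,
\begin{equation}\label{eq:flat}
 \big\||T|-d_X^{-1/2}\big\|_2\le\tfrac3c\,\|\partial T\|_2 .
\end{equation}
This holds because, by \eqref{eq:abs}, the unit vector $|T|$ lies within $\sqrt2\|\partial T\|_2/c$ of a non-negative scalar.

\begin{definition}
A sequence $(\cX_n)$ of finite families of models is \emph{admissible} if all their members are $c$-expanders for a single $c>0$, and every choice of $X_n\in\cX_n$ defines a $*$-homomorphism $\cA\to\prod_\omega B(H_{X_n})$ by $u_{ab}\mapsto(X_{n,ab})_n$.
\end{definition}

Suppose that $V_n:H_n\to H_n'$ are partial isometries whose ranks are $1-o(1)$ times both dimensions. Conjugation by $(V_n)$ identifies the two ultraproducts. We call this a \emph{negligible change}. The pruning step in the next proof follows \cite{kun,alt}.

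\begin{lemma}\label{le.dec}
After a negligible change, there are an admissible sequence $(\cX_n)$ and integers $m_X\ge1$ such that $\pi(u)$ is represented by the models
\begin{equation}\label{eq:dec}
 U_n=\bigoplus_{X\in\cX_n}X\otimes1_{m_X}\quad\text{on}\quad H_n=\bigoplus_{X\in\cX_n}H_X\otimes\bC^{m_X}.
\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{th.alt}, $\pi(\cA)'\cap\cM=\prod_\omega A_n$. Lift the $\pi(u_{ab})$ to self-adjoint contractions and average the lifts over the unitary group of $A_n$. The averages represent the same elements. They have the form \eqref{eq:dec}, with $A_n=\bigoplus1\otimes M_{m_X}$.

Give the block $X$ the weight $d_Xm_X/\dim H_n$, and put
\[
 e(X)=d_X^{-1}\max_{\|x\|\le1}\big(\kappa\|x-\tr(x)\|_2^2-\|\partial x\|_2^2\big)\ge0 .
\]
Let $x=\bigoplus x_X\otimes1$ be the direct sum of maximizers. Its expectation onto $A_n$ is $\bigoplus\tr(x_X)$. So \eqref{eq:T}, applied in $L^2(\cM)$, shows that the weighted mean of $e(X)$ tends to $0$.

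Let $p_1,p_2,\dots$ be polynomials spanning the relations of $\cA$, scaled so that $\|p_l(X)\|\le2^{-l}$ when the $X_{ab}$ are contractions. The weighted mean of $e'(X)=\sum_l\tr(p_l(X)^*p_l(X))$ also tends to $0$. After discarding blocks of total weight $o(1)$, we may assume that $e(X)+e'(X)=o(1)$ uniformly.

It remains to turn each block into an expander. Choose a projection $q$ on $H_X$ of maximal rank subject to $\tr q\le\frac34$ and $\|\partial q\|_2^2\le\frac\kappa8\Tr q$. Then
\[
 e(X)\ge\kappa\tr(q)(1-\tr q)-\tfrac\kappa8\tr q\ge\tfrac\kappa8\tr q ,
\]
so $\tr q=o(1)$. Let $X'$ be the compression of $X$ by $1-q$, with derivation $\partial'$. Replacing each $X$ by $X'$ is a negligible change, and $e'(X')=o(1)$.

Let $0\ne p\le1-q$ be a projection of at most half the rank of $1-q$. For large $n$ we have $\tr(q+p)\le\frac34$, so maximality gives
\[
 \tfrac\kappa8\Tr(q+p)<\|\partial(q+p)\|_2^2\le\|\partial q\|_2^2+\|\partial'p\|_2^2 .
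\]
Hence $\|\partial'p\|_2^2>\frac\kappa8\Tr p$. Now let $T$ be self-adjoint on $H_{X'}$, with orthonormal eigenvectors $f_s$ and eigenvalues $t_s$. Then
\[
 \|\partial'T\|_2^2=\sum_{s,s'}g_{ss'}(t_s-t_{s'})^2,\qquad g_{ss'}=\sum_{a,b}|\langle X'_{ab}f_s,f_{s'}\rangle|^2 .
\]
The weighted graph $(g_{ss'})$ has degrees at most $N^2$ and, by the above, edge expansion at least $\kappa/16$. Cheeger's inequality gives $\|\partial'T\|_2\ge c\|T-\tr(T)\|_2$ with $c=c(\kappa,N)>0$. The squares of both sides are additive over real and imaginary parts, so $X'$ is a $c$-expander.
\end{proof}

\subsection{Fusion with exact representations}

Fix an admissible sequence $(\cX_n)$ with constant $c$, and put $\eta=\min(c/24,\sqrt\kappa/2)$. For $X,Y\in\cX_n$ and a finite-dimensional representation $\rho$, let
\[
 \cL(X,\rho,Y)\subset B(X,\rho\otimes Y)
\]
be the span of the eigenvectors of $\partial^*\partial$ with eigenvalue at most $\eta^2$. Put $F^\rho_{XY}=\dim\cL(X,\rho,Y)$. The matrix $F^\rho$ depends only on the class of $\rho$ and is additive in $\rho$. By \eqref{eq:frob}, $T\mapsto\bar T$ carries $\cL(X,\rho,Y)$ onto $\cL(Y,\rho^*,X)$. In particular $F^\sigma$ is symmetric.

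From now on $o(1)$ denotes a quantity that tends to $0$ \emph{uniformly in the members of $\cX_n$ and in $\rho$}. The uniformity in $\rho$ is the point of the next lemma.

\begin{lemma}\label{le.gap}
Every unit vector $T\in\cL(X,\rho,Y)$ satisfies $\|\partial T\|_2=o(1)$.
\end{lemma}

\begin{proof}
Otherwise there are $X_n,Y_n\in\cX_n$, representations $\rho_n$, and unit eigenvectors $T_n\in\cL(X_n,\rho_n,Y_n)$ whose eigenvalues converge to some $s$ with $0<s\le\eta^2<\kappa$.

Call a sequence $R_n\in B(X_n,\rho_n\otimes Y_n)$ \emph{tame} if $\|R_n\|=O(d_{X_n}^{-1/2})$ and $\|\bar R_n\|=O(d_{Y_n}^{-1/2})$. Let $\cK$ be the closure of the tame sequences in the Hilbert space ultraproduct. For a scalar matrix $z$ and operators $x,y$ we have
\[
 \overline{(z\otimes y)Rx}=(\bar z\otimes x^*)\bar Ry^*,\qquad
 \|Rx\|_2\le\|R\|\|x\|_2,\qquad\|(1\otimes y)R\|_2\le\|\bar R\|\|y\|_2 .
\]
By the first formula, $\cK$ is invariant under multiplication by bounded sequences of such $z$, $y$ and $x$. By the other two and admissibility, the relations of $\cA$ evaluated at $X_n$ or $Y_n$ act as zero on $\cK$. Thus $\cK$ carries two left actions of $\cA$, through $\rho_n$ and $Y_n$, and a right action through $X_n$, all commuting. Combining the left actions by $\Delta$ makes $\cK$ a Hilbert bimodule.

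By \eqref{eq:T}, the self-adjoint operator $(\partial^*\partial)_\omega$ has no spectrum in $(0,\kappa)$ on its invariant subspace $\cK$. Therefore the eigenvector $(T_n)$ is orthogonal to $\cK$.

On the other hand, let $p_n$ be the spectral projection of $|T_n|$ for $[0,2d_{X_n}^{-1/2}]$, and let $p'_n$ be that of $|\bar T_n|$ for $[0,2d_{Y_n}^{-1/2}]$. Since $t\le2(t-t_0)$ for $t\ge2t_0$, formulas \eqref{eq:flat} and \eqref{eq:frob} give
\[
 \|T_n(1-p_n)\|_2\le6\eta/c,\qquad\|\bar T_n(1-p_n')\|_2\le6\eta/c .
\]
So the tame sequence $(1\otimes p_n')T_np_n$ lies within $12\eta/c\le\frac12$ of $(T_n)$. This is a contradiction.
\end{proof}

Let $T=V|T|$ be the polar decomposition of a unit vector in $\cL(X,\rho,Y)$. By the lemma and \eqref{eq:flat}, $\||T|-d_X^{-1/2}\|_2=o(1)$. Consequently
\begin{equation}\label{eq:polar}
 \|T-d_X^{-1/2}V\|_2=o(1),\qquad\rank V=(1-o(1))d_X,\qquad\|\partial V\|_2=o(d_X^{1/2}),
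\end{equation}
and for every operator $D$ with values in $H_X$,
\begin{equation}\label{eq:mult}
 \|TD\|_2\le d_X^{-1/2}\|D\|_2+o(1)\|D\| .
\end{equation}

Call $\cX_n$ \emph{reduced} if $F^\varepsilon_{XY}=0$ whenever $X\ne Y$. We may assume this in Lemma~\ref{le.dec}. Indeed, choose a maximal reduced subfamily. For each remaining $X$ there is a unit vector $T\in\cL(X,\varepsilon,Y)$ with $Y$ in the subfamily. By \eqref{eq:polar} for $T$ and $T^*$, replacing each such block $X$ by its $Y$ is a negligible change. For the rest of the section $(\cX_n)$ is reduced.

\begin{lemma}\label{le.super}
For large $n$ and all $\rho$, we have $F^\sigma F^\rho\le F^{\sigma\otimes\rho}$ entrywise.
\end{lemma}

\begin{proof}
Fix $X,Y\in\cX_n$ and put $d=d_X$. Choose an orthonormal basis of $\cL(Z,\sigma,X)$ for each $Z\in\cX_n$. List all the basis vectors as $T_\alpha=V_\alpha|T_\alpha|\in\cL(Z_\alpha,\sigma,X)$. Each $Z$ occurs $F^\sigma_{XZ}$ times among the $Z_\alpha$. The rank estimate in \eqref{eq:polar}, for $T_\alpha$ and $\bar T_\alpha$, gives
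\[
 M^{-1}-o(1)\le d_{Z_\alpha}/d\le M+o(1).
\]

We claim that
\begin{equation}\label{eq:orth}
 \|V_\alpha^*V_\beta-\delta_{\alpha\beta}\|_2=o(d^{1/2}).
\end{equation}
We have $\|\partial(V_\alpha^*V_\beta)\|_2=o(d^{1/2})$ by the Leibniz rule. If $Z_\alpha\ne Z_\beta$, the claim follows because the family is reduced. If $Z_\alpha=Z_\beta$, it follows from expansion, since $\tr(V_\alpha^*V_\beta)=\Tr(T_\alpha^*T_\beta)+o(1)$.

There are at most $M^2$ indices $\alpha$. For if there were $M^2+1$ of them, the corresponding $V_\alpha$ would map a space of dimension at least $(M+M^{-1}-o(1))d$ into $\bC^M\otimes H_X$, with kernel of dimension $o(d)$ by \eqref{eq:orth}.

Now consider the linear map
\[
 \bigoplus_\alpha\cL(Z_\alpha,\rho,Y)\to B(\sigma\otimes X,\rho\otimes Y),\qquad(R_\alpha)\mapsto R=\sum_\alpha R_\alpha V_\alpha^* .
\]
Its domain has dimension $(F^\sigma F^\rho)_{XY}$. Suppose that $\max_\alpha\|R_\alpha\|_2=1$. By \eqref{eq:mult} and \eqref{eq:orth}, $\|RV_\beta-R_\beta\|_2=o(1)$ for all $\beta$, so $\|R\|_2\ge1-o(1)$. By the Leibniz rule, Lemma~\ref{le.gap}, and \eqref{eq:mult} with $D=(\partial(V_\alpha^*))_{ab}$, we also have $\|\partial R\|_2=o(1)$.

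So for large $n$ the map is injective, and $\|\partial R\|_2\le\eta\|R\|_2$ on its image. By \eqref{eq:frob}, the isometry $R\mapsto\overline{R^*}$ carries this image to a subspace of $B(X,\sigma\otimes\rho\otimes Y)$ with the same property. The min-max principle finishes the proof.
\end{proof}

\begin{lemma}\label{le.finite}
For large $n$ and all $X,Y\in\cX_n$, at most $4d_Xd_Y$ classes of irreducible representations $x$ have $F^x_{XY}\ne0$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_s$ be distinct such classes. Let $\rho=\bigoplus x_i$ act on $K$, with isotypic projections $p_i$. Choose a unit vector $T\in\cL(X,\rho,Y)$ whose $s$ components all have norm $s^{-1/2}$.

The operators $D_{ec}=\sum_bY_{eb}Y_{cb}-\delta_{ec}$ are uniformly bounded, and $\|D_{ec}\|_2=o(d_Y^{1/2})$ by admissibility. So \eqref{eq:mult} for $\bar T$ gives $\|(1\otimes D_{ec})T\|_2=o(1)$. Multiplying $(\partial T)_{ab}$ by $1\otimes Y_{eb}$ and summing over $b$, we obtain
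\begin{equation}\label{eq:leg}
 \Big\|(\rho(u_{ae})\otimes1)T-\sum_b(1\otimes Y_{eb})TX_{ab}\Big\|_2=o(1).
\end{equation}
Put $E=B(X,Y)$, and let $Z_{ae}$ be the self-adjoint operator $y\mapsto\sum_bY_{eb}yX_{ab}$ on $E$. Regard $T\in K\otimes E$ as an operator $Q$ from the conjugate space of $E$ to $K$. Then \eqref{eq:leg} says that $\|\rho(u_{ae})Q-Q\overline{Z_{ae}}\|_2=o(1)$.

By \eqref{eq:abs}, the operator $P=|Q^*|$ on $K$ satisfies $\|[\rho(u_{ae}),P]\|_2=o(1)$. It has $\|P\|_2=1$, $\rank P\le d_Xd_Y$ and $\|p_iP\|_2=s^{-1/2}$. Let $z=\sum z_ip_i$ be the orthogonal projection of $P$ onto the commutant of $\rho$. By \eqref{eq:T} in the bimodule $B(K)$ we have $\|P-z\|_2=o(1)$, while $|z_i|\le\|p_iP\|_2$. Hence, for large $n$,
\[
 \tfrac12\le\|z\|_2^2=\Tr(zP)\le s^{-1/2}\Tr P\le(d_Xd_Y/s)^{1/2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.kesten}]
Represent $\pi(u)$ as in \eqref{eq:dec} with $(\cX_n)$ reduced. For large $n$, Lemma~\ref{le.super} gives the entrywise inequalities
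\[
 (F^\sigma)^\ell\le F^{\sigma^{\otimes\ell}}\le r(\sigma)^\ell\sum_{x\text{ irreducible}}F^x\qquad(\ell\ge1).
\]
The last sum is finite by Lemma~\ref{le.finite}, and it does not depend on $\ell$. Keep $n$ fixed and let $\ell\to\infty$. Since $F^\sigma$ is a finite symmetric matrix, we obtain
\begin{equation}\label{eq:norm}
 \|F^\sigma\|\le r(\sigma).
\end{equation}

Fix $C>\|\xi\|$ and $C'>\|\bar\xi\|$. We can lift $\xi$ to matrices $\zeta=\zeta^{(n)}$ over $B(H_n)$ with $\|\zeta\|\le C$ and $\|\bar\zeta\|\le C'$. To do so, start with any bounded lift, and put $d=\dim H_n$. The spectral subspaces of $|\zeta|$ above $C$ and of $|\bar\zeta|$ above $C'$ have dimension $o(d)$. They lie in $\bC^k\otimes H_n^0$ for a subspace $H_n^0$ of dimension $o(d)$. Compress all entries of $\zeta$ to the orthogonal complement of $H^0_n$.

The columns $\zeta_j\in B(U_n,\sigma\otimes U_n)$ satisfy $\|\partial\zeta_j\|_2^2=o(d)$. Let $\zeta_j^{XY}$ be the orthogonal projection of $\zeta_j$ onto $\cL(X,\sigma,Y)\otimes M_{m_Y\times m_X}(\bC)$, and put $t_{XY}=\sum_j\|\zeta_j^{XY}\|_2^2$. On the orthogonal complement of all these subspaces $\partial^*\partial\ge\eta^2$. Therefore
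\[
 \|\zeta\|_2^2=\sum_{X,Y}t_{XY}+o(d).
\]
The ranges of the operators in $\cL(X,\sigma,Y)\otimes M_{m_Y\times m_X}(\bC)$ span a space of dimension at most $F^\sigma_{XY}d_Xm_Y$. If $p$ is the projection onto that space, then
\[
 t_{XY}\le\|p\zeta\|_2^2\le C^2F^\sigma_{XY}d_Xm_Y .
\]
The same argument for $\bar\zeta$ gives $t_{XY}\le C'^2F^\sigma_{XY}d_Ym_X$. Take geometric means, and use $\sum_Xd_Xm_X=d$ and \eqref{eq:norm}:
\[
 \sum_{X,Y}t_{XY}\le CC'\sum_{X,Y}F^\sigma_{XY}\sqrt{d_Xm_X}\sqrt{d_Ym_Y}\le CC'\,r(\sigma)\,d .
\]
Divide by $d$, pass to the limit, and let $C\to\|\xi\|$ and $C'\to\|\bar\xi\|$.
\end{proof}

\section{Twisted products with free orthogonal quantum groups}\label{se.twist}

Let $\Gamma$ be finitely generated, and let $\sigma$ be a real representation on $\bC^L$ with $L\ge3$. Let $\cO$ be the CQG algebra of $O_L^+$. It is the algebra generated by the entries of an $L\times L$ matrix $v$ with $vv^t=v^tv=1$, and its involution fixes the $v_{ij}$. Its irreducible corepresentations are the ranges $v^{(\ell)}\subset v^{\otimes\ell}$ of the Jones--Wenzl projections, and all intertwiners are generated by the vector $t=\sum e_i\otimes e_i$ and its adjoint \cite{ban96}. The dual of $O_L^+$ is residually finite \cite{chi15,chi20}.

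Define $\cA_\sigma$ to be the quotient of the free product $\cA*\cO$ by the relations
\begin{equation}\label{eq:rel}
 \Big(\sum\sigma(a_{(1)})\otimes a_{(2)}\Big)\,v=v\,\Big(\sum\sigma(a_{(2)})\otimes a_{(1)}\Big)\qquad(a\in\cA).
\end{equation}
For a unitary corepresentation $x$ of $\cA$, put $U^x=(\id\otimes\sigma)(x)$. Then \eqref{eq:rel} reads
\begin{equation}\label{eq:rtt}
 U^x_{12}\,x_{13}v_{23}=v_{23}x_{13}\,U^x_{12}.
\end{equation}
This says that a scalar unitary intertwines two unitary corepresentations. So $\cA_\sigma$ is a finitely generated CQG algebra of Kac type. We denote the corresponding discrete quantum group by $\Gamma_\sigma$. The construction is an instance of the double crossed product of \cite{dt}.

\begin{theorem}\label{th.twist}
Let $\Gamma$ and $\sigma$ be as above.
\begin{enumerate}
\item[(a)] If the tensor powers of $\sigma$ are jointly faithful on $\cA$, then $\Gamma_\sigma$ is linear.
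\item[(b)] If $\Gamma$ is hyperlinear and $\sigma$ is amenable, then $\Gamma_\sigma$ is hyperlinear.
\item[(c)] Suppose that $\Gamma$ has property (T) and $\sigma=\sigma_0\oplus\varepsilon^{\oplus k}$, where $\sigma_0$ is real of dimension $M$ and $Mk/(M+k)>r(\sigma_0)$. Then $\Gamma_\sigma$ is not hyperlinear.
\end{enumerate}
\end{theorem}

If $\sigma_0$ is not amenable, the inequality in (c) holds for all large $k$. So (b) and (c) imply Theorem~\ref{th.3}. We first determine the structure of $\cA_\sigma$.

\begin{proposition}\label{pr.structure}
Multiplication is a coalgebra isomorphism $\cA\otimes\cO\to\cA_\sigma$, and the Haar state satisfies $h(ab)=h(a)h(b)$ for $a\in\cA$ and $b\in\cO$. The compact quantum group $\widehat{\Gamma_\sigma}$ is monoidally equivalent to $\widehat\Gamma\times O_L^+$, and is a twist of it by a unitary $2$-cocycle.
\end{proposition}

\begin{proof}
Multiplication is a coalgebra map, and it is onto by \eqref{eq:rtt}. To prove injectivity we construct a representation of $\cA_\sigma$.

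Let $\cA$ act on $L^2(\cH_\sigma)$ by $\lambda(a)f=f(\,\cdot\,a)$. This is a $*$-representation by the orthogonality relations, and $\lambda(a)(fg)=\sum(\lambda(a_{(1)})f)(\lambda(a_{(2)})g)$. Let $W_{ij}$ and $W'_{ij}$ be left and right multiplication by $w_{ij}$. The matrices $W$ and $W'$ are orthogonal, and
\[
 (1\otimes\lambda(a))W=W\sum\sigma(a_{(1)})\otimes\lambda(a_{(2)}),\qquad
 (1\otimes\lambda(a))W'=W'\sum\sigma(a_{(2)})\otimes\lambda(a_{(1)}).
\]
Let $\cC$ be the $*$-algebra generated by $\lambda(\cA)$ and the $W_{ij}$, and define $\cC'$ likewise with $W'$. The two identities show that the formulas
\[
 \Pi(a)=\sum\lambda(a_{(1)})\otimes a_{(2)}\otimes1\otimes\lambda(a_{(3)}),\qquad
 \Pi(v_{ij})=\sum_{l,m}W_{li}\otimes1\otimes v_{lm}\otimes W'_{mj}
\]
respect \eqref{eq:rel}. They therefore define a $*$-homomorphism $\Pi:\cA_\sigma\to\cC\otimes\cA\otimes\cO\otimes\cC'$. Invariance of the Haar states of $\cA$ and $\cO$ gives
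\begin{equation}\label{eq:slice}
 (\id\otimes h\otimes h\otimes\id)\Pi(ab)=h(a)h(b)1 .
\end{equation}
If $\sum a_ib_i=0$ in $\cA_\sigma$, it follows that $\sum h(aa_i)h(b_ib)=0$ for all $a\in\cA$ and $b\in\cO$. By faithfulness $\sum a_i\otimes b_i=0$. This proves the first assertion, and the formula for the Haar state follows from it.

The coalgebra isomorphism shows that $x\boxtimes y\mapsto x\otimes y$ is an equivalence between the corepresentation categories of $\cA\otimes\cO$ and $\cA_\sigma$. By \eqref{eq:rtt}, the unitary $U^x_{1,\ell+1}\cdots U^x_{12}$ followed by the flip is an isomorphism $x\otimes v^{\otimes\ell}\to v^{\otimes\ell}\otimes x$. These isomorphisms are multiplicative in both variables and natural in $x$. They are natural in $v^{\otimes\ell}$ because the symmetric vector $t$ is invariant under $\sigma\otimes\sigma$. They thus make the equivalence unitary monoidal. As it preserves the underlying Hilbert spaces, its monoidal structure is a unitary $2$-cocycle.
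\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.twist}]
\textbf{(a)} Write $L=q+q^{-1}$ with $0<q<1$, and choose $\alpha\in\bC$ with $\alpha^2=-q$. On $\bC^L\otimes\bC^L$ let $\Sigma$ be the flip and let $e=tt^*$. Then $e^2=Le$ and $e\Sigma=\Sigma e=e$. Put
\[
 R_\pm=(\alpha^{\pm1}+\alpha^{\mp1}e)\Sigma=\alpha^{\pm1}\Sigma+\alpha^{\mp1}e .
\]
Up to the flip, these are the two crossings of the Kauffman bracket. They are inverse to each other, because $\alpha^2+\alpha^{-2}+L=0$. Transposition in the first leg exchanges $\Sigma$ with $e$, and hence $R_+$ with $R_-$. So $v\mapsto R_\pm$ satisfies $vv^t=v^tv=1$. Since $e$ commutes with $\sigma\otimes\sigma$, the assignments $a\mapsto\sigma(a)$ and $v\mapsto R_\pm$ also satisfy \eqref{eq:rel}. We obtain two $\cA_\sigma$-modules $E_\pm$ of dimension $L$.

Let $I$ be the common annihilator of the tensor powers of $E_+\oplus E_-$. It suffices to show that the Haar state vanishes on $I$. Indeed, $z\in I$ then gives $h(z^*z)=0$, so $z=0$.

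Consider the matrix coefficient $\varphi(z)=L^{-1}\langle zt,t\rangle$ of $E_+\otimes E_-$. As $t$ is $\cA$-invariant, $\varphi(ab)=\varepsilon(a)\varphi(b)$ for $a\in\cA$ and $b\in\cO$. The matrix $L(\id\otimes\varphi)(v^{\otimes\ell})$ is the Kauffman bracket of a loop encircling $\ell$ parallel strands. On the Jones--Wenzl projection such a loop acts by the scalar $-\alpha^{2\ell+2}-\alpha^{-2\ell-2}$ \cite[Chapter 14]{lic}. Thus
\[
 (\id\otimes\varphi)(v^{(\ell)})=(-1)^\ell\,\frac{q^{\ell+1}+q^{-\ell-1}}{q+q^{-1}} .
\]
These scalars are distinct. By interpolation, $\varepsilon\otimes h$ is a pointwise limit of convolution polynomials in $\varphi$.

If $\psi$ is a matrix coefficient of a tensor power of $E_+$, it follows that the functional
\[
 \psi*(\varepsilon\otimes h)=\psi|_\cA\otimes h
\]
vanishes on $I$. The restrictions $\psi|_\cA$ span $\cH_\sigma$. By hypothesis $\cH_\sigma$ separates the points of $\cA$, so it is pointwise dense in $\cA^*$. Hence $h\otimes h$ vanishes on $I$.

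\smallskip
\textbf{(b)} Take the sets $\Phi$ of Proposition~\ref{pr.folner} with $\epsilon\to0$, and let $P$ be the projection of $L^2(\cH_\sigma)$ onto the span of the coefficients of the members of $\Phi$. It commutes with $\lambda(\cA)$, and $(1-P)W'_{ij}P$ has rank at most $\epsilon\rank P$. So compression by these projections defines a unital $*$-homomorphism from $\cC'$ to a matrix ultraproduct. The conjugate sets do the same for $\cC$.

Tensor these two maps with trace-preserving embeddings of $\cA$ and $\cO$, and compose with $\Pi$. By \eqref{eq:slice}, the resulting map from $\cA_\sigma$ to a matrix ultraproduct preserves the Haar trace.

\smallskip
\textbf{(c)} Suppose that $\pi:\cA_\sigma\to\cM$ is trace-preserving. Let $\xi$ be the upper right $M\times k$ corner of $\pi(v)$. The corresponding corner of \eqref{eq:rel} is
\[
 (\sigma_0\otimes\pi)(a)\,\xi=\xi\,(1_k\otimes\pi(a))\qquad(a\in\cA).
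\]
We have $\bar\xi=\xi$ and $\|\xi\|\le1$, and $h(v_{ij}^2)=1/(M+k)$. Theorem~\ref{th.kesten} gives $Mk/(M+k)\le r(\sigma_0)$, contrary to the assumption.
\end{proof}

\section{Bicrossed products and the failure of Malcev's theorem}\label{se.bicr}

It remains to find a property (T) quantum group with a non-amenable representation whose tensor powers are jointly faithful. No ordinary group has one.

Let $G=PGL_3(\bQ_2)$ and $K=PGL_3(\bZ_2)$. Let $\Lambda<G$ be Mumford's lattice \cite{mum} (see also \cite{cmsz}), which acts simply transitively on $G/K$. As a lattice in $G$, it has property (T). It is commensurable with the group of $\bZ[1/2]$-points of the projective unitary group of a definite Hermitian form on $\bQ(\sqrt{-7})^3$. The rational points of that group commensurate $\Lambda$, and they are dense in $G$ by weak approximation.

Since $G=K\Lambda$ and $K\cap\Lambda=\{e\}$, the two subgroups form a matched pair. Let $\Gamma$ be the discrete dual of their bicrossed product \cite[Section 3]{fmp}. We need only the following facts about it. It is of Kac type, with group algebra
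\[
 \cA=\cA(K)\rtimes\Lambda .
\]
Here $\cA(K)$ is the algebra of locally constant functions on $K$, and $\Lambda$ acts by left translation on $K\cong G/\Lambda$. The algebra $\cA(K)$, with its usual coproduct, is a Hopf subalgebra. Finally, $\varepsilon(f\gamma)=f(e)$ and $h(f\gamma)=\delta_{\gamma,e}\int_Kf$.

The following is the precise form of Theorem~\ref{th.1}.

\begin{theorem}\label{th.example}
There is a real representation $\sigma$ of $\Gamma$, of some dimension $L$, such that $\Gamma_\sigma$ is linear and not hyperlinear. In particular $\Gamma_\sigma$ is not residually finite and does not have property (F). Its dual is a unitary $2$-cocycle twist of $\widehat\Gamma\times O_L^+$, whose discrete dual is residually finite.
\end{theorem}

Property (T) for bicrossed products of this kind is due to Arano--Vaes \cite{av} and Vaes--Valvekens \cite{vv}. We include a short proof, using an argument of Ioana and Shalom \cite{is}.

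\begin{proposition}\label{pr.T}
$\Gamma$ has property (T). In particular it is finitely generated.
\end{proposition}

\begin{proof}
Suppose that a representation has almost invariant unit vectors but no non-zero invariant vector. By property (T) of $\Lambda$, we may take the vectors to be $\Lambda$-invariant. Their spectral measures $\nu_n$ on $K$ are $\Lambda$-invariant and converge to $\delta_e$. Also $\nu_n(\{e\})=0$, since the spectral projection of $\{e\}$ sends $\Lambda$-invariant vectors to $\Gamma$-invariant ones.

Near $e$, each $\gamma\in\Lambda$ acts on $K$ by conjugation. Push the $\nu_n$ forward by the map $g\mapsto[\log g]$ from a punctured neighborhood of $e$ to the projective space of $\mathfrak{sl}_3(\bQ_2)$. A weak limit point is an $\mathrm{Ad}(\Lambda)$-invariant probability measure. Averaging over $G/\Lambda$ gives an $\mathrm{Ad}(G)$-invariant one.

By Poincar\'e recurrence, every point of its support is fixed by $\mathrm{diag}(2,1,1)$ and by all conjugates of this element, hence by $SL_3(\bQ_2)$. This contradicts the irreducibility of the adjoint representation.
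\end{proof}

\begin{proposition}\label{pr.sigma}
$\Gamma$ has a real finite-dimensional representation $\sigma_0$ which is not amenable and whose tensor powers are jointly faithful. In particular $\Gamma$ is residually finite.
\end{proposition}

\begin{proof}
The stabilizer of $g\in K$ is $\Lambda\cap g\Lambda g^{-1}$. Since the commensurator of $\Lambda$ is dense, the points with finite orbit are dense in $K$. The compact $2$-adic analytic group $K$ has an open Frattini subgroup. So there is a finite $\Lambda$-invariant set $\Omega\ni e$ that generates a dense subgroup of $K$. This subgroup is Zariski dense in $PGL_3$, and hence non-amenable by the Tits alternative.

Let $\rho$ be the natural representation of $\cA(K)\rtimes\Lambda$ on $\ell^2(\Omega)$. Put $\sigma_0=\rho\oplus\rho^*$ and $M=2|\Omega|$. Let $\mu$ be the average of the uniform measures on $\Omega$ and $\Omega^{-1}$. Under the Hopf subalgebra $\cA(K)$, the representation $\sigma_0^{\otimes\ell}$ splits into weight spaces indexed by $g\in K$, of dimensions $M^\ell\mu^{*\ell}(g)$. Invariant vectors have weight $e$. Therefore
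\[
 \dim\End(\sigma_0^{\otimes\ell})\le M^{2\ell}\mu^{*2\ell}(e),
\]
and Kesten's criterion gives $r(\sigma_0)<M$.

Let $\chi_\ell$ be the normalized character of $\sigma_0^{\otimes\ell}$. The support of $\mu$ contains $e$ and generates every finite continuous quotient of $K$, so $\mu^{*\ell}$ converges weakly to Haar measure. Thus $\chi_\ell(f)\to h(f)$ for $f\in\cA(K)$.

Let $e\ne\gamma\in\Lambda$. Its fixed point set $K^\gamma=\{g\in K:g^{-1}\gamma g\in\Lambda\}$ is closed. It lies in countably many cosets of the centralizer of $\gamma$, a proper algebraic subgroup, so it is Haar null. Since $\gamma$ permutes the weight spaces,
\[
 |\chi_\ell(f\gamma)|\le\|f\|_\infty\,\mu^{*\ell}(K^\gamma)\to0 .
\]
Hence $\chi_\ell\to h$ pointwise. If $a\in\cA$ acts as zero in all tensor powers, then $h(a^*a)=0$, so $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.example}]
Take $\sigma_0$ from Proposition~\ref{pr.sigma}, of dimension $M$. Choose $k$ with $Mk/(M+k)>r(\sigma_0)$, and put $\sigma=\sigma_0\oplus\varepsilon^{\oplus k}$ and $L=M+k$. Then $\Gamma_\sigma$ is linear by Theorem~\ref{th.twist}(a). It is not hyperlinear by Theorem~\ref{th.twist}(c) and Proposition~\ref{pr.T}. Both $\Gamma$ and $\widehat{O_L^+}$ are residually finite, and so is their product. Proposition~\ref{pr.structure} gives the remaining assertion.
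\end{proof}

\begin{remark}
The algebra $\cA_\sigma$ embeds in a product of matrix algebras. So the compatibility with the involution in the definition of residual finiteness in \cite{bbcw} cannot be dropped, even in the Kac case, without losing property (F) and hyperlinearity. Our example contains a property (T) quantum subgroup, but its linearity comes from the free orthogonal factor. We do not know whether a linear discrete quantum group that itself has property (T) must be residually finite.
\end{remark}

\end{document}
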